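\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\slt}{\mathfrak{sl}_2}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{The $u$-invariant and the period-index problem for surfaces over all real closed fields}
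\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
This article settles the two-dimensional case of {\sc Pfister}'s conjecture on the $u$-invariant. Let $K$ be a field of transcendence degree $2$ over an arbitrary real closed field $R$.

First, we prove that $u(K)\le 4$. {\sc Benoist} obtained this bound for $R=\R$ by Hodge theory, and his argument does not carry over to non-archimedean $R$. In particular, we find that $u(R(t_1,t_2))=4$ for every real closed field $R$.

Second, we prove that period and index coincide for every Brauer class of $K$ that vanishes over all real closures of $K$.

The main tool is a local-global principle for the index of a biquaternion algebra on a surface over a complete real closed field. We prove it by gluing modules along the Berkovich projective line.

We also derive a statement over $\R$ itself: the degree of an isotropic vector can be bounded in terms of the degrees of the coefficients of the form alone.
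\end{abstract}


\section{Introduction}

A basic task in the algebraic theory of quadratic forms is to decide how many variables force a form over a given field to have a nontrivial zero \cite{EKM08,Lam05,Pfister95}. For function fields over an algebraically closed field, the answer comes from the theorem of {\sc Tsen} and {\sc Lang} \cite{Lang52}: in transcendence degree $n$, every quadratic form in more than $2^n$ variables is isotropic.

Over a real field, counting variables cannot be enough, because a sum of squares has no nontrivial zero. {\sc Elman} and {\sc Lam} \cite{EL73} therefore restricted attention to the forms for which the orderings give no obstruction. A nondegenerate quadratic form over a field $F$ is called \emph{torsion} if some positive multiple of it is hyperbolic. By {\sc Pfister}'s local-global principle, this happens exactly when the form is hyperbolic over every real closure of $F$. The \emph{$u$-invariant} $u(F)$ is the supremum of the dimensions of the anisotropic torsion forms over $F$. If $F$ is nonreal, that is, has no ordering, then all forms are torsion and $u(F)$ is the classical $u$-invariant.

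In 1982, {\sc Pfister} \cite{Pfister82} proposed the following real analogue of the {\sc Tsen}--{\sc Lang} theorem. For nonreal fields it is the quadratic case of a conjecture made by {\sc Lang} in 1953 \cite{Lang53}.

\begin{conj}\label{conj:pfister}
If $K$ has transcendence degree $n$ over a real closed field, then $u(K)\le 2^n$.
\end{conj}

The cases $n=0$ and $n=1$ are classical. For $n=2$, the classical methods give $u(K)\le 6$, and they leave open whether $u(R(t_1,t_2))$ is $4$ or $6$ \cite{EL73,Pfister82}. In 2019, {\sc Benoist} \cite{Benoist19} answered this question when the ground field is the field of real numbers.

\begin{theorem}[{\sc Benoist}]\label{thm:benoist}
If $K$ is finitely generated of transcendence degree $2$ over $\R$, then $u(K)\le 4$.
\end{theorem}

Many theorems pass from $\R$ to all real closed fields by {\sc Tarski}'s principle. For an existence statement about rational functions, however, this requires a bound on their degrees that does not depend on the coefficients of the problem. The proof of Theorem~\ref{thm:benoist} uses Hodge theory and approximation arguments, and it provides no such bound. To our knowledge, $u(K)\le 6$ has remained the best published bound valid for all real closed ground fields.

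We prove Conjecture~\ref{conj:pfister} for $n=2$ in full.

\begin{theorem}\label{thm:main}
Let $K$ be a field of transcendence degree at most $2$ over a real closed field $R$. Then
\[
u(K)\le 4.
\]
Equality holds if $K$ is finitely generated of transcendence degree $2$ over $R$.
\end{theorem}

Our second result requires some notation for Brauer groups. The period $\per(\alpha)$ of a class $\alpha\in\Br(F)$ is its order, and the index $\ind(\alpha)$ is the degree of the division algebra that represents it. {\sc De Jong} \cite{deJong04} proved that the two are equal when $F$ has transcendence degree $2$ over an algebraically closed field of characteristic zero. We write $\Br_0(F)$ for the group of classes that vanish over every real closure of $F$. Thus $\Br_0(F)=\Br(F)$ if $F$ is nonreal.

\begin{theorem}\label{thm:periodindex}
Let $K$ be a field of transcendence degree $2$ over a real closed field $R$. Then
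\[
\ind(\alpha)=\per(\alpha)\qquad\mbox{for all }\alpha\in\Br_0(K).
\]
\end{theorem}

The case $R=\R$ is again due to {\sc Benoist} \cite{Benoist19}. Once Theorem~\ref{thm:main} is known for all real closed fields, the missing degree bounds follow. We state them for the plane, where they appear to be new already for $R=\R$.

\begin{cor}\label{cor:degree}
For every integer $d$ there is an integer $D(d)$ with the following property. Let $R$ be real closed and let $f_1,\ldots,f_6\in R[t_1,t_2]$ be nonzero polynomials of degree at most $d$. Assume that exactly three of them are positive at each point of $R^2$ where none of them vanishes. Then
\[
f_1h_1^2+\ldots+f_6h_6^2=0
\]
for some $h_1,\ldots,h_6\in R[t_1,t_2]$ of degree at most $D(d)$, not all zero.
\end{cor}

Theorem~\ref{thm:benoist} is the base case of an induction on the ground field. The induction step combines two known circles of ideas. The first is the field patching of {\sc Harbater}, {\sc Hartmann} and {\sc Krashen} \cite{HHK09}, in the form that {\sc Mehmeti} \cite{Mehmeti19} developed on Berkovich curves. It yields local-global principles for curves over complete fields. The second is the use of twisted vector bundles with fixed determinant and of their elementary modifications, as in the work of {\sc de Jong} \cite{deJong04} and {\sc Lieblich} \cite{Lieblich08}. Our contribution is to use such modifications to make patching work on a surface.

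The remaining sections are arranged as follows. In Section~\ref{sec:localglobal}, we prove a local-global principle for biquaternion algebras (Theorem~\ref{thm:localglobal}). We first collect the facts on torsion forms and on patching that we need, then construct families of modules, and finally glue members of these families. In Section~\ref{sec:bound}, we verify the local hypotheses and prove Theorem~\ref{thm:main}. In Section~\ref{sec:consequences}, we deduce Theorem~\ref{thm:periodindex} and Corollary~\ref{cor:degree}. All fields have characteristic zero.


\section{Local-global principle for biquaternion algebras}\label{sec:localglobal}

\subsection{Reduction to the completions of $R(t)$}\label{sec:setting}

In this section, $R$ is a real closed field that is complete for a nontrivial non-archimedean absolute value, and the value group $|R^\times|$ is countable. We put $k=R(t)$ and denote by $\PP$ the Berkovich projective line over $R$ \cite{Berkovich90}.

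We attach a complete valued field $k_x\supset k$ to each point $x\in\PP$. If $x$ is \emph{rigid}, that is, a closed point of the algebraic projective line, then $k_x$ is the completion of $k$ for the order of vanishing at $x$. Every other point $x$ is an absolute value on $k$ that extends the one on $R$, and $k_x$ is the corresponding completion.

\begin{theorem}\label{thm:localglobal}
Let $C$ be a smooth projective geometrically connected curve over $k$, and put $K=k(C)$. Let $A$ be a tensor product of two quaternion algebras over $K$ whose class lies in $\Br_0(K)$. If $A$ has index at most $2$ over $k_x(C)$ for every $x\in\PP$, then $A$ has index at most $2$ over $K$.
\end{theorem}

\begin{remark}
The algebra $A$ has dimension $16$, so its index is at most $2$ exactly when it has a module of dimension $8$. The hypothesis provides such modules over the pieces of a finite cover of $\PP$. They are isomorphic on the overlaps, but the isomorphisms have zeros and poles on $C$, and this prevents us from gluing them. We therefore extend the modules to vector bundles on $C$ and let each bundle move in a family parametrized by an affine space. Patching then selects parameters for which the bundles themselves are isomorphic on the overlaps.
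\end{remark}

The proof of Theorem~\ref{thm:localglobal} is given in Subsection~\ref{sec:proofLG}, after the necessary tools.

\subsection{Torsion forms and Brauer classes}

We use the following standard facts, for which we refer to \cite{EKM08,KMRT98,Lam05}. As usual, $I^nF$ is the $n$th power of the fundamental ideal of the Witt ring of $F$.

\begin{itemize}
\item[(F1)] ({\sc Albert}) Every Brauer class of period at most $2$ and index at most $4$ is the class of a biquaternion algebra $A=(a,b)\otimes(c,d)$. The \emph{Albert form} $q_A=\langle a,b,-ab,-c,-d,cd\rangle$ lies in $I^2F$. It is isotropic if and only if $\ind(A)\le2$, and hyperbolic if and only if $A$ is split \cite[\S16]{KMRT98}. Hence $q_A$ is torsion if and only if the class of $A$ lies in $\Br_0(F)$.

\item[(F2)] ({\sc Elman} and {\sc Lam}) If $I^{n+1}F(\sqrt{-1})=0$, then $I^{n+1}F$ is torsion-free \cite[\S35]{EKM08}. By the {\sc Tsen}--{\sc Lang} theorem, this applies when $F$ has transcendence degree at most $n$ over a real closed field.

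\item[(F3)] ({\sc Springer}) Let $F$ be a henselian valued field with value group $\Gamma$ and residue field $\bar F$ of characteristic zero. A form over $F$ has one residue form for each class in $\Gamma/2\Gamma$. It is anisotropic, hyperbolic or torsion if and only if all its residue forms are. In particular, $u(F)\le|\Gamma/2\Gamma|\,u(\bar F)$ when $\Gamma/2\Gamma$ is finite.
\end{itemize}

The next lemma is known; part (c) goes back to {\sc Pfister} \cite{Pfister82}. We include the short proof.

\begin{lemma}\label{lem:forms}
Let $F$ have transcendence degree $n\le2$ over a real closed field.
\begin{itemize}
\item[(a)] If $n\le1$, then $u(F)\le2^n$.
\item[(b)] If $D$ is a quaternion algebra whose class lies in $\Br_0(F)$, then $\Nrd:D^\times\to F^\times$ is surjective.
\item[(c)] If every torsion Albert form over $F$ is isotropic, then every class of period $2$ in $\Br_0(F)$ has index $2$, and $u(F)\le4$.
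\end{itemize}
\end{lemma}

\begin{proof}
Let $q$ be a torsion form. There is a torsion form $r$ of dimension $1$ or $2$ with $q-r\in I^2F$. Indeed, if $\dim q$ is odd, then $F$ is nonreal and every form is torsion. If $\dim q$ is even, then its signed discriminant $d$ is positive at every ordering and we take $r=\langle1,-d\rangle$.

(a) The case $n=0$ is clear. For $n=1$, (F2) gives $q=r$ in the Witt ring.

(b) The norm form $n_D$ is torsion. For $f\in F^\times$, the form $\langle1,-f\rangle\otimes n_D$ is a torsion element of $I^3F$, so it is hyperbolic by (F2). Thus $n_D\cong fn_D$, and $n_D$ represents $f$.

(c) A class of period $2$ has index at most $2$ over $F(\sqrt{-1})$ by {\sc de Jong}'s theorem, and hence index at most $4$ over $F$. The first claim now follows from (F1). In particular, the Clifford invariant of $q-r$ is the class of a quaternion algebra $D$ in $\Br_0(F)$. The torsion element $q-r-n_D$ lies in $I^3F$ by {\sc Merkurjev}'s theorem, so it is zero. The form $r\perp n_D$ has dimension at most $6$ and is isotropic by (b). Therefore the anisotropic part of $q$ has dimension at most $4$.
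\end{proof}

\subsection{Patching over the Berkovich line}

The space $\PP$ is a compact tree. Since $|R^\times|$ is countable, the points of type $3$ are dense in each of its segments. Cutting $\PP$ at finitely many such points shows that every open cover has a refinement of the following kind; these are the nice covers with a parity function of \cite{Mehmeti19}.

A \emph{nice cover} is a finite cover $\cU=\cU_1\sqcup\cU_2$ of $\PP$ by connected affinoid domains such that the members of $\cU_i$ are pairwise disjoint for $i=1,2$, and the set $\Sigma$ of points lying in two members is finite and consists of points of type $3$.

For $U\in\cU$, let $F_U$ be the fraction field of the integral domain $\cO(U)$. It contains $k$, and it embeds in $k_x$ for every $x\in U\cap\Sigma$. We set
\[
B_i=\prod_{U\in\cU_i}\cO(U),\qquad F_i=\prod_{U\in\cU_i}F_U,\qquad F_\Sigma=\prod_{x\in\Sigma}k_x .
\]
Every $U$ meets $\Sigma$, so $B_i\subset F_i\subset F_\Sigma$. We give $F_\Sigma$ the maximum norm $|\cdot|$ and the Banach algebras $B_i$ their supremum norms $\|\cdot\|$, so that $|z|\le\|z\|$ for $z\in B_i$. We have
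\begin{equation}\label{eq:patch}
k\mbox{ is dense in }F_\Sigma,\qquad F_1\cap F_2=k,\qquad B_1+B_2=F_\Sigma .
\end{equation}
The first statement is weak approximation. The other two follow from {\sc Tate}'s acyclicity theorem and GAGA \cite{Berkovich90}. Indeed, an element of $F_1\cap F_2$ is a global section of $\cO(\Delta)$ for some divisor $\Delta$ and hence a rational function, and the cokernel of $B_1\oplus B_2\to F_\Sigma$ is $H^1(\PP,\cO)=0$.

\begin{lemma}\label{lem:cover}
Under the hypotheses of Theorem~\ref{thm:localglobal}, there are a nice cover $\cU$ and finite extensions $k\subset\ell_U\subset F_U$ such that $A$ has index at most $2$ over $\ell_U(C)$ for every $U\in\cU$.
\end{lemma}

\begin{proof}
Fix $x\in\PP$. After clearing denominators, an isotropic vector of $q_A$ over $k_x(C)$ has the form $\sum_jc_je_j$, where $c_j\in k_x$ and the vectors $e_j\in K^6$ are linearly independent over $k$. The conditions $q_A(\sum_jc_je_j)=0$ and $(c_j)\neq0$ define a $k$-scheme of finite type with a $k_x$-point. This point is a smooth point of the reduced closure of its image. We choose \'etale coordinates on that closure and move their values slightly into $k$. The implicit function theorem then gives a solution whose coordinates generate a finite extension $\ell$ of $k$ inside $k_x$.

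The elements of $k_x$ that are algebraic over $k$ lie in the fraction field of the local ring $\cO_{\PP,x}$. This is because $\cO_{\PP,x}$ is a henselian discrete valuation ring if $x$ is rigid, and a henselian valued field otherwise \cite[Theorems~2.1.5 and~2.3.3]{Berkovich93}. Hence $\ell=k(f)$ for a function $f$ that is analytic on a connected open neighborhood $W_x$ of $x$. Any nice cover that refines the cover $(W_x)$ has the required property.
\end{proof}

From now on we fix such a cover. The following lemma is a nonlinear form of {\sc Cartan}'s lemma. Its proof is the successive approximation argument used for algebraic groups in \cite{HHK09,Mehmeti19}.

\begin{lemma}\label{lem:factor}
For each $x\in\Sigma$, let $\theta_x$ be an analytic map from a neighborhood of $a_x\in k_x^m$ to $k_x^m$ whose derivative at $a_x$ is invertible. Put $a=(a_x)\in F_\Sigma^m$ and $\theta=\prod_x\theta_x$. Then there are points $s\in F_1^m$ arbitrarily close to $a$ with $\theta(s)\in F_2^m$.
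\end{lemma}

\begin{proof}
By (\ref{eq:patch}) and the open mapping theorem, there is $c\ge1$ such that every $e\in F_\Sigma^m$ can be written as $e=e''-e'$ with $e'\in B_1^m$, $e''\in B_2^m$ and $\|e'\|,\|e''\|\le c|e|$. Choose a matrix $L$ over $k$ with $|\theta'(a)L-I|\le1/(2c)$. For all sufficiently small $\rho>0$, we have
\begin{equation}\label{eq:contract}
|\theta(\tilde a+Ly)-\theta(\tilde a+Ly')-(y-y')|\le\frac{|y-y'|}{2c}
\end{equation}
whenever $|\tilde a-a|,|y|,|y'|\le\rho$. Choose $\tilde a,b\in k^m$ with $|\tilde a-a|\le\rho$ and $|\theta(\tilde a)-b|\le\rho/c$.

Starting from $y_0=z_0=0$, we define
\[
e_j=\theta(\tilde a+Ly_j)-b-z_j=e_j''-e_j',\qquad y_{j+1}=y_j+e_j',\qquad z_{j+1}=z_j+e_j'' .
\]
By induction, (\ref{eq:contract}) and the ultrametric inequality give $|y_j|\le\rho$ and $|e_{j+1}|\le|e_j'|/(2c)\le|e_j|/2$. Hence $y_j$ and $z_j$ converge to elements $y\in B_1^m$ and $z\in B_2^m$. The point $s=\tilde a+Ly$ lies in $F_1^m$ and satisfies $\theta(s)=b+z\in F_2^m$. It tends to $a$ as $\rho\to0$.
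\end{proof}

We also fix an $\cO_C$-order $\cA$ in $A$. For a field $F\supset k$, a \emph{lattice over $F$} is a vector bundle of rank $8$ on $C_F$ with a left action of $\cA$.

\begin{cor}\label{cor:glue}
Assume that we are given a lattice $E_U$ over $F_U$ for each $U\in\cU$, and that $E_U$ and $E_{U'}$ become isomorphic over $k_x$ whenever $x\in U\cap U'\cap\Sigma$. Then $\ind(A)\le2$.
\end{cor}

\begin{proof}
We first glue vector spaces. Suppose that finite-dimensional $F_U$-spaces $W_U$ are given, together with isomorphisms between their extensions to $k_x$ for all $x\in\Sigma$. Since $\PP$ is connected, they all have the same dimension $r$. In given bases, the isomorphisms form a matrix $g\in\GL_r(F_\Sigma)$. Lemma~\ref{lem:factor}, applied to $h\mapsto gh$ at the identity, gives $h\in\GL_r(F_1)$ with $gh\in\GL_r(F_2)$. We may therefore choose the bases so that they correspond to each other at every $x$. As $F_1\cap F_2=k$, the $k$-space $W$ of compatible families $(w_U)$ satisfies $W\otimes_kF_U=W_U$ for all $U$.

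Now fix a closed point $P\in C$ and isomorphisms between the lattices at the points of $\Sigma$. We apply the above to the spaces $H^0(C_{F_U},E_U(jP))$ and take the union over $j\ge0$. The compatible families form a module $W$ over $\cA(C\setminus P)$, and $W\otimes_kF_U$ is the module of sections of $E_U$ away from $P$. Hence $W\otimes_{\cO(C\setminus P)}K$ is an $A$-module of dimension $8$ over $K$. So $A$ is not a division algebra.
\end{proof}

\subsection{Oriented lattices}

Let $L$ be an extension of $K$. An $A_L$-module $M$ of dimension $8$ exists if and only if $\ind(A_L)\le2$, and it is then unique up to isomorphism. Its endomorphism algebra $D$ is a quaternion algebra with the same Brauer class as $A_L$.

We attach a determinant line to $M$. Since $A$ has period at most $2$, we can fix an isomorphism $A\otimes A\cong\End_K(Q)$. Let $\omega\in A\otimes A$ be the Goldman element \cite[\S3]{KMRT98}. If $A$ is split, say $A=\End(N)$, then $\omega$ is the map that exchanges the two factors of $N\otimes N$. Let $\tau$ exchange the two factors of $M\otimes_LM$. The map $\omega\tau$ is $A\otimes A$-linear, and we define
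\[
\delta(M)=\{f\in\Hom_{A\otimes A}(Q,M\otimes_LM)\;:\;\omega\tau f=-f\}.
\]
This construction is functorial in $M$ and commutes with extension of $L$. In the split case we have $M=N\otimes V$ with $\dim V=2$ and $Q\cong N\otimes N$, and $\omega\tau$ exchanges the two copies of $V$. Thus $\delta(M)\cong\bigwedge^2V$. It follows that $\delta(M)$ is always a line and that $\gamma\in D^\times$ acts on it by $\Nrd(\gamma)$.

Choose a finite set $T$ of closed points of $C$ such that, outside $T$, the entries of $q_A$ are units, $\cA$ is an Azumaya algebra, and $\cA\otimes\cA=\End(\mathcal Q)$ for a vector bundle $\mathcal Q$ with generic fiber $Q$. For a closed point $P$, we write $\cO_P$ for the \emph{completed} local ring, $K_P$ for its fraction field and $\kappa(P)$ for the residue field. Note that $\kappa(P)$ has transcendence degree $1$ over $R$.

For each $P\in C$, we now fix an $\cA\otimes\cO_P$-module $\Lambda_P$ that is free of rank $8$ over $\cO_P$, and a basis $e_P$ of $\delta(\Lambda_P\otimes K_P)$.
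\begin{itemize}
\item Let $P\in T$. By (F3) and Lemma~\ref{lem:forms}(a) we have $u(K_P)\le4$, so $A$ has index at most $2$ over $K_P$. Hence a pair $(\Lambda_P,e_P)$ exists, and we choose one arbitrarily.
\item Let $P\notin T$. The reduction of $q_A$ is a torsion element of $I^2\kappa(P)$, so it is hyperbolic by (F2). Hence $A$ splits over $K_P$. We write $\cA\otimes\cO_P=\End(N_P)$ and identify $\mathcal Q\otimes\cO_P$ with $N_P\otimes N_P$. We put $\Lambda_P=N_P\otimes\cO_P^2$ and let $e_P$ be the standard basis of $\bigwedge^2\cO_P^2$.
\end{itemize}

Let $\ell$ be a finite extension of $k$. An \emph{oriented lattice} over $\ell$ is a pair $(E,\varepsilon)$, where $E$ is a lattice over $\ell$ with generic fiber $M$ and $\varepsilon$ is a basis of $\delta(M)$, subject to the following condition. For every closed point $P'\in C_\ell$, lying above $P\in C$, there is an $\cA$-linear isomorphism
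\[
\Lambda_P\otimes\cO_{P'}\longrightarrow E\otimes\cO_{P'}
\]
that takes $e_P$ to $\varepsilon$. We call it a \emph{frame} at $P'$. An oriented lattice remains one over any finite extension of $\ell$.

\begin{lemma}\label{lem:oriented}
Assume that $A$ has index at most $2$ over $\ell(C)$.
\begin{itemize}
\item[(a)] There is an oriented lattice over $\ell$.
\item[(b)] For any two oriented lattices $(E,\varepsilon)$ and $(E',\varepsilon')$ over $\ell$, there is an $A$-linear isomorphism $\varphi$ between their generic fibers that takes $\varepsilon$ to $\varepsilon'$ and identifies $E$ with $E'$ at all points above $T$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $M$ be a module of dimension $8$ over $\ell(C)$. At each point $P'$ above a point $P\in T$, we identify the completion of $M$ with $\Lambda_P\otimes K_{P'}$. By weak approximation, $\delta(M)$ has a basis $\varepsilon$ such that $\varepsilon/e_P$ is a unit with residue $1$ at all these points. Such a unit is a square, and a scalar $\lambda$ acts on $\delta$ by $\lambda^2$. After rescaling the identifications by units, we therefore have $\varepsilon=e_P$.

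Let $E$ be a lattice with generic fiber $M$ whose completions above $T$ are the modules $\Lambda_P\otimes\cO_{P'}$. At any other point $P'$, the completion of $E$ has the form $N_P\otimes V_{P'}$ with $V_{P'}$ free of rank $2$. A frame exists there exactly when $\varepsilon$ generates $\bigwedge^2V_{P'}$. This holds at all but finitely many points, because the modules $\bigwedge^2V_{P'}$ are the completions of a line bundle, namely the sheaf of those $f\in\delta(M)$ with $f(\mathcal Q)\subset E\otimes E$. At the remaining points we change $E$ by rescaling one basis vector of $V_{P'}$.

(b) Start with any isomorphism $\varphi$ between the generic fibers. By Lemma~\ref{lem:forms}(b), applied to $\ell(C)$, we can compose it with an element of $D^\times$ so that it takes $\varepsilon$ to $\varepsilon'$. At a point $P'$ above $T$, two frames give an isomorphism $E\otimes\cO_{P'}\to E'\otimes\cO_{P'}$. It has the form $\varphi\gamma_{P'}$, where $\gamma_{P'}\in D\otimes K_{P'}$ has reduced norm $1$. The variety $\Nrd=1$ is a smooth affine quadric with a rational point, so it satisfies weak approximation. Choose $\gamma\in D$ of reduced norm $1$ sufficiently close to all the $\gamma_{P'}$, and replace $\varphi$ by $\varphi\gamma$.
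\end{proof}

\subsection{Families of lattices}

We move a lattice by changing it at finitely many points, in the manner of the uniformization of $\SL_2$-bundles by loop groups \cite{DS95}.

Let $S\subset C\setminus T$ be a nonempty finite set of closed points and let $n\ge1$. We write $\cO_P=\kappa(P)[[\pi]]$ for $P\in S$. For a field $F\supset k$, we put
\[
\cO_S^F=\prod_{P\in S}(\kappa(P)\otimes_kF)[[\pi]],\qquad K_S^F=\cO_S^F[1/\pi],
\]
and we omit the superscript when the field is clear. Let $\mathcal L$ be the finite-dimensional $k$-space of sums $\sum_{|j|\le n}c_j\pi^j$ with $c_j\in\prod_{P\in S}\kappa(P)$. We regard $\Aff=\mathcal L^7$ as an affine space over $k$. The nilpotent matrices
\[
\nu_1=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
\nu_2=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
\nu_3=\begin{pmatrix}1&1\\-1&-1\end{pmatrix}
\]
form a basis of $\slt$. For $s=(s_1,\ldots,s_7)\in\Aff(F)$, we define $g(s)\in\SL_2(K_S^F)$ by
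\[
g(s)=(1+s_1\nu_1)(1+s_2\nu_2)(1+s_3\nu_1)(1+s_4\nu_2)\cdot(1+s_5\nu_1)(1+s_6\nu_2)(1+s_7\nu_3).
\]
The first four factors will carry one lattice to another, and the last three will supply all infinitesimal deformations.

Let $(E,\varepsilon)$ be an oriented lattice over $\ell$, and let $\iota$ be a choice of frames at the points above $S$. For $F\supset\ell$ and $s\in\Aff(F)$, we denote by $E(s)$ the lattice over $F$ that agrees with $E_F$ away from $S$ and whose completion above $S$ is $\iota\big(N\otimes g(s)(\cO_S^F)^2\big)$. Here $N=\prod_{P\in S}N_P$. This construction commutes with extension of $F$.

\begin{lemma}\label{lem:family}
Let $(E,\varepsilon)$, $(E',\varepsilon')$ and $\varphi$ be as in Lemma~\ref{lem:oriented}(b). Assume that $\varphi$ identifies $E$ with $E'$ away from $S$, and choose frames $\iota$ and $\iota'$ above $S$. Let $F\supset\ell$ be a field that is complete for a nontrivial absolute value. Then, for all sufficiently large $n$, there are a point $a\in\Aff(\ell)$ and an analytic isomorphism $\theta$ from a neighborhood of $a$ in $\Aff(F)$ onto a neighborhood of $0$ such that
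\[
E(s)\cong E'(\theta(s))
\]
for all $s$ in the domain of $\theta$.
\end{lemma}

\begin{proof}
We identify the generic fibers by means of $\varphi$. Let $\cD\subset D$ be the ring of $\cA$-linear endomorphisms of $E$ over the affine curve $(C\setminus S)_\ell$, and let $\cD^0$ consist of its elements of reduced trace zero. For $\gamma\in D$, the map $\iota'^{-1}\gamma\iota$ is given by a $2\times2$ matrix $[\gamma]$ over $K_S$. Both frames respect the orientation, so $\det[\gamma]=\Nrd(\gamma)$.

Over a field, every matrix of determinant $1$ is a product of four elementary matrices in the order in which they occur in $g(s)$. We write $[1]^{-1}$ in this way and truncate the entries of the four factors. Since $\SL_2(\cO_S)$ is open in $\SL_2(K_S)$, we obtain for large $n$ a point $a\in\Aff(\ell)$ with $a_5=a_6=a_7=0$ and
\[
m_0:=[1]\,g(a)\in\SL_2(\cO_S).
\]
Let $\mathcal E$ be the vector bundle of $\cA$-linear endomorphisms of $E'$ of reduced trace zero. We also take $n$ so large that $H^1(C_\ell,\mathcal E(nS))=0$. This means that
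\begin{equation}\label{eq:H1}
\slt(K_S)=\iota'^{-1}\cD^0\iota'+\pi^{-n}\slt(\cO_S).
\end{equation}

Consider the triples $(s,s',\gamma)\in\Aff\times\Aff\times\cD$ such that $\Nrd(\gamma)=1$ and the matrix
\[
m(s,s',\gamma)=g(s')^{-1}\,[\gamma]\,g(s)
\]
has no pole. For such a triple, $[\gamma]$ has a pole of order at most $14n$, which confines $\gamma$ to a finite-dimensional subspace of $\cD$. The triples therefore form an affine scheme $Z$ of finite type over $\ell$. It contains the rational point $z=(a,0,1)$. A point of $Z(F)$ gives an isomorphism $\gamma:E(s)\to E'(s')$. Indeed, away from $S$ the inverse of $\gamma$ is $\Trd(\gamma)-\gamma$, and above $S$ the matrix $m(s,s',\gamma)$ lies in $\SL_2(\cO_S^F)$.

We claim that both projections $Z\to\Aff_\ell$ are smooth at $z$, and we check the infinitesimal lifting criterion. Let $B$ be a local Artin $\ell$-algebra with residue field $\ell$, and let $J$ be a proper ideal that is annihilated by the maximal ideal. Take a $B/J$-point of $Z$ that reduces to $z$, together with a lift to $B$ of one of its two images in $\Aff$. Lift the other two coordinates arbitrarily, and call the result $(s,s',\gamma)$. We have $\Nrd(\gamma)=1+\eta$ with $\eta\equiv0$ modulo $J$. After multiplying $\gamma$ by $1-\eta/2$, we may assume that $\Nrd(\gamma)=1$. Since $\SL_2$ is smooth, we can then write
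\[
m(s,s',\gamma)=(1+X)\,\tilde m,\qquad \tilde m\in\SL_2(\cO_S\otimes B),\quad X\in\slt(K_S)\otimes J .
\]
Our task is to remove the pole of $X$ without changing the prescribed coordinate. Three changes are available.
\begin{itemize}
\item Replacing $\gamma$ by $(1+Y)\gamma$ with $Y\in\cD^0\otimes J$ preserves the reduced norm and adds $\iota'^{-1}Y\iota'$ to $X$.
\item Adding $\eta_1,\eta_2,\eta_3\in\mathcal L\otimes_kJ$ to $s_5,s_6,s_7$ adds $m_0\xi m_0^{-1}$ to $X$, where $\xi=\sum_j\eta_j\nu_j$.
\item Adding $\eta_1,\eta_2,\eta_3$ to $s'_5,s'_6,s'_7$ adds $-\xi$ to $X$.
\end{itemize}
By (\ref{eq:H1}), the first change reduces the order of the pole of $X$ to at most $n$. The elements $\xi$ represent all classes of $\big(\pi^{-n}\slt(\cO_S)/\slt(\cO_S)\big)\otimes J$, and conjugation by $m_0$ permutes these classes. Hence either one of the last two changes removes the remaining pole. This proves the claim.

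Near $z$, the set $Z(F)$ is thus an analytic manifold and both projections to $\Aff(F)$ are submersions. The kernels of their derivatives at $z$ have the same dimension, so they have a common complement. Choose a submanifold through $z$ whose tangent space is this complement. Both projections restrict to local isomorphisms on it, and we let $\theta$ be the inverse of the first followed by the second.
\end{proof}

\subsection{Proof of the local-global principle}\label{sec:proofLG}

\begin{proof}(Theorem~\ref{thm:localglobal})
Take $\cU$ and the fields $\ell_U$ from Lemma~\ref{lem:cover}. By Lemma~\ref{lem:oriented}(a), there is an oriented lattice $(E_U,\varepsilon_U)$ over each $\ell_U$.

A point $x\in\Sigma$ lies in exactly one $U\in\cU_1$ and exactly one $U'\in\cU_2$. Let $\ell_x$ be the compositum of $\ell_U$ and $\ell_{U'}$ in $k_x$; it is a finite extension of $k$. Over $\ell_x$, Lemma~\ref{lem:oriented}(b) gives an isomorphism $\varphi_x$ between the generic fibers of $E_U$ and $E_{U'}$. It identifies the two lattices outside finitely many points, none of which lies above $T$. Choose a nonempty finite set $S\subset C\setminus T$ that contains the images of these points for all $x\in\Sigma$. For every $U$, choose frames of $E_U$ above $S$ that are defined over $\ell_U$.

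We now take $n$ so large that Lemma~\ref{lem:family} applies for all $x\in\Sigma$, with $F=k_x$. This gives points $a_x$ and local analytic isomorphisms $\theta_x$ of $\Aff(k_x)$. By Lemma~\ref{lem:factor}, there are points $s_U\in\Aff(F_U)$, one for each $U\in\cU$, such that
\[
\theta_x(s_U)=s_{U'}\quad\mbox{in }\Aff(k_x)
\]
whenever $U\in\cU_1$, $U'\in\cU_2$ and $x\in U\cap U'$. The lattices $E_U(s_U)$ therefore satisfy the hypothesis of Corollary~\ref{cor:glue}, and $\ind(A)\le2$.
\end{proof}


\section{The upper bound $u(K)\le4$}\label{sec:bound}

We call a real closed field \emph{good} if $u(K)\le4$ for all its extensions $K$ of transcendence degree at most $2$. We have to show that every real closed field is good. A torsion form is defined, and is already torsion, over a finitely generated subextension. By Lemma~\ref{lem:forms}(a), it thus suffices to consider finitely generated extensions of transcendence degree $2$. In particular, $\R$ is good by Theorem~\ref{thm:benoist}.

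\subsection{Isotropy over the fields $k_x(C)$}

The local hypotheses of Theorem~\ref{thm:localglobal} concern curves over complete fields. For these we can use the following local-global principle of {\sc Mehmeti} \cite{Mehmeti19}.

\begin{theorem}[{\sc Mehmeti}]\label{thm:mehmeti}
Let $k'$ be a field of characteristic zero that is complete for a nontrivial non-archimedean absolute value, and let $F$ be the function field of a normal irreducible projective curve over $k'$. Let $V(F)$ be the set of nontrivial valuations of rank one on $F$ that either extend the valuation of $k'$ or are trivial on $k'$. A quadratic form of dimension at least $3$ over $F$ is isotropic if and only if it is isotropic over the completion $F_v$ for every $v\in V(F)$.
\end{theorem}

\begin{lemma}\label{lem:local}
Let $R$ and $k=R(t)$ be as in Subsection~\ref{sec:setting}, and assume that the residue field $R_0$ of $R$ is real closed and good. Let $C$ be a smooth projective geometrically connected curve over $k$. Then $u(k_x(C))\le4$ for every $x\in\PP$.
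\end{lemma}

\begin{proof}
Let $R_x$ and $\Gamma_x$ be the residue field and the value group of $R$ for the valuation induced by $k_x$. If $x$ is rigid, then $R_x=R$ and $\Gamma_x$ is trivial. Otherwise $R_x=R_0$ and $\Gamma_x=|R^\times|$. In both cases $\Gamma_x$ is divisible.

For a henselian valued extension $L$ of $k_x$, let $n(L)$ be the transcendence degree of its residue field over $R_x$, and let $e(L)$ be the rational rank of $\Gamma_L/\Gamma_x$. We claim that
\begin{equation}\label{eq:local}
u(L)\le2^{\,n(L)+e(L)}\qquad\mbox{if }n(L)+e(L)\le2 .
\end{equation}
Since $\Gamma_x$ is divisible, we have $|\Gamma_L/2\Gamma_L|\le2^{e(L)}$. By (F3), it suffices to show that the residue field of $L$ has $u$-invariant at most $2^{n(L)}$. For $n(L)\le1$ this is Lemma~\ref{lem:forms}(a). If $n(L)=2$, then $e(L)=0$. So $x$ is not rigid, and the bound holds because $R_x=R_0$ is good. This proves (\ref{eq:local}).

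Completion changes neither the residue field nor the value group. {\sc Abhyankar}'s inequality \cite{EP05} therefore gives $n(k_x)+e(k_x)\le1$. Put $F=k_x(C)$ and let $v\in V(F)$. If $v$ extends the valuation of $k_x$, then the same inequality gives $n(F_v)+e(F_v)\le2$, and hence $u(F_v)\le4$. If $v$ is trivial on $k_x$, then $v$ is discrete and its residue field $L$ is a finite extension of $k_x$. In this case $u(L)\le2$ by (\ref{eq:local}), and $u(F_v)\le2u(L)\le4$ by (F3).

A torsion form of dimension at least $5$ over $F$ is thus isotropic over every $F_v$. By Theorem~\ref{thm:mehmeti}, it is isotropic over $F$.
\end{proof}

\begin{cor}\label{cor:complete}
Let $R$ be as in Subsection~\ref{sec:setting}. If the residue field of $R$ is real closed and good, then $R$ is good.
\end{cor}

\begin{proof}
Let $K$ be finitely generated of transcendence degree $2$ over $R$. If $K$ contains $\sqrt{-1}$, then $u(K)\le4$ by the {\sc Tsen}--{\sc Lang} theorem. Otherwise $K$ is a regular extension of $R$. By the {\sc Matsusaka}--{\sc Zariski} theorem \cite[\S10.5]{FJ08}, there is then a transcendental element $t\in K$ such that $K$ is regular over $k=R(t)$. Hence $K=k(C)$ for a smooth projective geometrically connected curve $C$ over $k$.

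Let $q_A$ be a torsion Albert form over $K$. By Lemma~\ref{lem:local}, it is isotropic over $k_x(C)$ for every $x\in\PP$. By (F1) and Theorem~\ref{thm:localglobal}, it is isotropic over $K$. Lemma~\ref{lem:forms}(c) now gives $u(K)\le4$.
\end{proof}

\subsection{Induction on the ground field}

\begin{lemma}\label{lem:descent}
Let $R\subset R'$ be real closed fields. If $R'$ is good, then so is $R$.
\end{lemma}

\begin{proof}
Let $K$ have transcendence degree $2$ over $R$, and let $q$ be a torsion form of dimension $m\ge5$ over $K$. Since $R$ is algebraically closed in $R'$, the ring $K\otimes_RR'$ is a domain. Its fraction field has transcendence degree $2$ over $R'$, so $q$ is isotropic over it. After clearing denominators, we obtain an isotropic vector $\sum_jc_je_j$, where $c_j\in R'$ and the $e_j\in K^m$ are linearly independent over $R$. The equation $q(\sum_jc_je_j)=0$ amounts to a finite system of quadratic equations over $R$ in the $c_j$. This system has a nonzero solution in $R'$, and hence one in $R$ by {\sc Tarski}'s principle \cite{BCR98}.
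\end{proof}

\begin{proof}(Theorem~\ref{thm:main})
We first assume that $R$ has finite transcendence degree over $\Q$, and we argue by induction on this degree. If $R$ is archimedean, then it embeds in $\R$ and is good by Lemma~\ref{lem:descent}.

Suppose that $R$ is not archimedean. Its convex subrings are valuation rings and form a finite chain. The largest proper one has rank one and so defines an absolute value on $R$. The value group is countable and divisible. The residue field $R_0$ is real closed and has smaller transcendence degree over $\Q$ than $R$, so it is good by induction. The completion $\hat R$ is henselian and has the same value group and residue field. It is therefore real closed \cite{EP05}. Corollary~\ref{cor:complete} shows that $\hat R$ is good, and Lemma~\ref{lem:descent} shows that $R$ is good.

Now let $R$ be arbitrary, let $t_1,t_2$ be a transcendence basis of $K$ over $R$, and let $q$ be a torsion form of dimension at least $5$ over $K$. Consider the coefficients of $q$ and the entries of an isometry between a multiple of $q$ and a hyperbolic form. These finitely many elements are algebraic over $R_1(t_1,t_2)$ for some real closed subfield $R_1\subset R$ of finite transcendence degree over $\Q$. Since $R_1$ is good, $q$ is isotropic over the field that they generate over $R_1(t_1,t_2)$, and hence over $K$. This proves $u(K)\le4$.

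Finally, assume that $K$ is the function field of a smooth surface over $R$. Choose a closed point with residue field $R(\sqrt{-1})$ and a function $h$, regular at this point, with value $\sqrt{-1}$ there. After adding an element of the maximal ideal to $h$, we may assume that $w=1+h^2$ belongs to a regular system of parameters $w,f$. The form $\langle1,-w\rangle\otimes\langle1,-f\rangle$ is torsion because $w$ is a sum of squares. By (F3), it is anisotropic over the field $R(\sqrt{-1})((w))((f))$, which contains $K$. Hence $u(K)\ge4$.
\end{proof}


\section{Consequences of the bound}\label{sec:consequences}

\subsection{Period and index}

\begin{proof}(Theorem~\ref{thm:periodindex})
Period and index are multiplicative over the primary components of $\alpha$, and these components lie in $\Br_0(K)$. The period always divides the index.

If $\per(\alpha)$ is odd, then neither invariant changes on passing to $K(\sqrt{-1})$, where {\sc de Jong}'s theorem applies. If $\per(\alpha)=2^j$ with $j\ge1$, we use induction on $j$, for all $K$ at once. The class $2^{j-1}\alpha$ has index $2$ by Theorem~\ref{thm:main} and Lemma~\ref{lem:forms}(c). It is therefore split by a quadratic extension $L$ of $K$. The class $\alpha_L$ lies in $\Br_0(L)$ and its period divides $2^{j-1}$. By induction its index divides $2^{j-1}$, and so $\ind(\alpha)$ divides $2^j$.
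\end{proof}

\subsection{Uniform degree bounds}

\begin{proof}(Corollary~\ref{cor:degree})
For fixed $d$, the hypothesis on $f_1,\ldots,f_6$ is a first-order condition on their coefficients in the language of ordered fields. So is the existence of a nonzero solution of degree at most $D$, for each fixed $D$. Suppose that no value of $D$ works. By the compactness theorem, there are then a real closed field $R$ and polynomials $f_1,\ldots,f_6$ over $R$ that satisfy the hypothesis and admit no nonzero solution of any degree.

By the {\sc Artin}--{\sc Lang} theorem \cite{BCR98}, the signs that the $f_i$ take at an ordering of $R(t_1,t_2)$ are also taken at some point of $R^2$. The form $\langle f_1,\ldots,f_6\rangle$ thus has signature zero at every ordering, so it is torsion. It is also anisotropic, which contradicts Theorem~\ref{thm:main}.
\end{proof}


\section{Conclusions}

We have shown that, for function fields of surfaces, the value of the $u$-invariant and the equality of period and index on $\Br_0$ do not depend on the real closed ground field. Hodge theory enters only through {\sc Benoist}'s theorem over $\R$. The passage to non-archimedean fields rests on Theorem~\ref{thm:localglobal}.

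The vanishing of the Brauer class at all orderings is used twice in the gluing. It splits the algebra at almost all closed points of $C$, which allows us to modify the lattices there, and it makes the reduced norm surjective, which allows us to match orientations. We have not determined when the local-global principle holds without this hypothesis.

Our argument does not address Conjecture~\ref{conj:pfister} for $n\ge3$. It depends on {\sc Albert}'s description of isotropy in terms of modules, and on the fact that vector bundles on a curve deform without obstruction. In higher dimension one would need a substitute for Lemma~\ref{lem:family}.

\begin{thebibliography}{99}

\bibitem{Benoist19}
O.~Benoist, \emph{The period-index problem for real surfaces}, Publ. Math. IH\'ES 130 (2019), 63--110.

\bibitem{Berkovich90}
V.~G.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Mathematical Surveys and Monographs 33, Amer. Math. Soc., 1990.

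\bibitem{Berkovich93}
V.~G.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993), 5--161.

\bibitem{BCR98}
J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{DS95}
V.~G.~Drinfeld and C.~Simpson, \emph{$B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. 2 (1995), 823--829.

\bibitem{EKM08}
R.~Elman, N.~Karpenko and A.~Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Colloquium Publications 56, Amer. Math. Soc., 2008.

\bibitem{EL73}
R.~Elman and T.~Y.~L
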